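\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Tail}{\mathrm{Tail}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\essosc}{ess\,osc}
\allowdisplaybreaks

\begin{document}

\title[Mixed parabolic equations with arbitrary L\'evy measures]{H\"older regularity for mixed local and nonlocal parabolic $p$-Laplace equations with arbitrary L\'evy measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mixed local and nonlocal equation of $p$-Laplace type
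\[
\partial_tu-\dive'\mathbf A(x,t,u,\nabla'u)+\mathcal Lu=f,\qquad 1<p<\infty,
\]
with measurable coefficients. The local part may act in only some of the variables, or be absent, and the jumps of $\mathcal L$ follow an arbitrary symmetric L\'evy measure. We prove that the De Giorgi--Nash--Moser H\"older estimate holds if and only if the associated symbol grows at least like some positive power at infinity. No scaling, isotropy, density or Poincar\'e inequality is assumed. We also show that a Sobolev inequality alone implies continuity, and we obtain a Liouville theorem. The iteration runs on sets built from the solution itself.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper deals with the interior regularity of weak solutions to the mixed equation
\begin{equation}\label{eq}
\partial_tu-\dive'\mathbf A(x,t,u,\nabla'u)+\mathcal Lu=f\quad\text{in }\Omega\times I,\qquad 1<p<\infty,
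\end{equation}
where $\Omega\subseteq\R^N$ is open, $I$ is an interval and $f$ is bounded. The local part acts in the first $n$ variables, $0\le n\le N$. Thus $\nabla'=(\partial_1,\dots,\partial_n)$, and $\mathbf A$ is a Carath\'eodory function with values in $\R^n$ such that
\begin{equation}\label{A}
\mathbf A(x,t,u,z)\cdot z\ge\Lambda^{-1}|z|^p,\qquad|\mathbf A(x,t,u,z)|\le\Lambda|z|^{p-1}.
\end{equation}
With $J_p(z)=|z|^{p-2}z$, the nonlocal part is
\[
\mathcal Lu(x,t)=\mathrm{P.V.}\int J_p\big(u(x,t)-u(x+h,t)\big)\,a(x,x+h,t)\,\nu(dh).
\]
Here $a$ is a Borel function with $\Lambda^{-1}\le a(x,y,t)=a(y,x,t)\le\Lambda$, and $\nu$ is any Borel measure on $\R^N\setminus\{0\}$ with
\begin{equation}\label{levy}
\nu(-E)=\nu(E),\qquad\int\min\{1,|h|^p\}\,\nu(dh)<\infty .
\end{equation}
The choice $\mathbf A=|\nabla'u|^{p-2}\nabla'u$, $a\equiv1$ gives the \emph{model equation}. For $p=2$, and up to a linear change of variables, the model operators are exactly the generators of symmetric L\'evy processes.

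We begin with what is known. The case $n=N$, $\nu=0$ is the theory of De Giorgi, Nash and Moser, extended to $p\neq2$ by DiBenedetto and Chen--DiBenedetto \cite{D93,DGV}. Consider next $\nu=|h|^{-N-sp}dh$. For $n=0$, H\"older continuity was proved in \cite{CCV,FK} when $p=2$, in \cite{DKP} for stationary solutions, and in \cite{DZZ,Liao} for the nonlinear evolution; see also the recent paper \cite{KWZ}. For $n=N$, the linear theory is due to Foondun \cite{Fo} and Chen--Kumagai \cite{CK}, and the nonlinear elliptic theory to Garain--Kinnunen \cite{GK}. Fang--Shang--Zhang \cite{FSZ}, whose paper is our starting point, proved H\"older continuity for the parabolic equation with $p>2$, and Shang--Zhang \cite{SZ} reached all $p>1$.

Other L\'evy measures have been treated class by class. Kassmann--Schwab \cite{KS} and Dyda--Kassmann \cite{DK} allow singular measures whose energies are comparable, on all small balls, to that of one fractional Laplacian. Kassmann--Mimica \cite{KM} consider isotropic kernels with more general scaling. Jumps along the axes, with a different order on each axis, were studied in \cite{ChK,ChKW} for $p=2$ and in \cite{ChKim} for nonlinear stationary problems. Chen--Kumagai--Wang \cite{CKW} work on doubling spaces with a given scale function, and adapted geometries for certain families of stable-like random walks are constructed in \cite{CKSWZ}. These approaches start from a family of balls, or boxes, on which the operator obeys scale invariant inequalities. Some structure is indeed needed: Barlow--Bass--Chen--Kassmann \cite{BBCK} found a symmetric kernel, lying between two fractional kernels of different orders, with a discontinuous bounded harmonic function.

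A general L\'evy measure comes with no such family of balls. It may be singular, its order may depend on the direction and on the scale, and its atoms may satisfy arithmetic relations. Our aim is to decide exactly for which pairs $(n,\nu)$ the H\"older estimate holds. The answer is given by the symbol
\[
\Psi(\xi):=\sum_{i=1}^n|\xi_i|^p+\int|e^{\mathrm i\xi\cdot h}-1|^p\,\nu(dh),
\]
and by the condition that, for some $s\in(0,1]$ and $c_*>0$,
\begin{equation}\label{H}\tag{H}
1+\Psi(\xi)\ge c_*|\xi|^{sp}\qquad\text{for all }\xi\in\R^N.
\end{equation}

To define weak solutions, write $D_hg(x)=g(x+h)-g(x)$ and, for open sets $U\subset U'$,
\begin{align*}
\E_U(g)&:=\sum_{i=1}^n\int_U|\partial_ig|^p\,dx+\int_U\int_{\{x+h\in U\}}|D_hg(x)|^p\,\nu(dh)\,dx,\qquad\E:=\E_{\R^N},\\
\Tail(u;U,U',I)&:=\esssup_{(x,t)\in U\times I}\Big(\int_{\{x+h\notin U'\}}|u(x+h,t)|^{p-1}\,\nu(dh)\Big)^{\frac1{p-1}}.
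\end{align*}
For $U\Subset U'$ the tail of a bounded function is finite. For the fractional kernel it is controlled by the usual parabolic tail.

\begin{definition}
A Borel function $u:\R^N\times I\to\R$ is a weak solution of \eqref{eq} if the following holds. For all open $U\Subset U'\Subset\Omega$ and compact $I'\subseteq I$, we have $u\in L^\infty(U'\times I')\cap C(I';L^2(U'))$, $\int_{I'}\E_{U'}(u)\,dt<\infty$ and $\Tail(u;U,U',I')<\infty$. Moreover
\[
-\int_I\int u\,\partial_t\varphi\,dxdt+\int_I\mathcal B_t(u,\varphi)\,dt=\int_I\int f\varphi\,dxdt
\]
for all $\varphi\in C_0^\infty(\Omega\times\operatorname{int}I)$, where
\[
\mathcal B_t(u,\varphi):=\int\mathbf A(x,t,u,\nabla'u)\cdot\nabla'\varphi\,dx+\frac12\iint J_p(D_hu)\,D_h\varphi\;a(x,x+h,t)\,\nu(dh)\,dx.
\]
\end{definition}

Note that local boundedness is part of this definition. The next two theorems form our main result.

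\begin{theorem}[H\"older continuity]\label{thm1}
Let $1<p<\infty$ and assume \eqref{H}. Let $R,M>0$, $\overline B_{2R}(x_0)\subset\Omega$ and $I=[t_0-M^{2-p}R^p,t_0]$. Suppose that $u$ is a weak solution of \eqref{eq} with
\[
\|u\|_{L^\infty(B_{2R}\times I)}+\Tail(u;B_R,B_{2R},I)+\|f\|_{L^\infty(B_R\times I)}^{1/(p-1)}\le M,
\]
the balls being centered at $x_0$. Then $u$ has a representative such that
\[
|u(x,t)-u(y,t')|\le CM\big(|x-y|+M^{p-2}|t-t'|\big)^\alpha
\]
on $B_{R/2}\times[t_0-M^{2-p}(R/2)^p,t_0]$. The exponent $\alpha\in(0,1)$ depends only on $N,p,s,\Lambda$. The constant $C$ depends in addition on $R$, $c_*$ and an upper bound for the integral in \eqref{levy}.
\end{theorem}

\begin{theorem}[Necessity]\label{thm2}
Let $1<p<\infty$. Each of the following statements implies \eqref{H} for some $s$ and $c_*$.
\begin{itemize}
\item[(i)] There are $r,C>0$ and $\alpha\in(0,1)$ such that $[u]_{C^\alpha(B_r)}\le C$ for all time independent solutions of the model equation in $\R^N$ with $|u|\le1$ and $|f|\le1$.
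\item[(ii)] For all $\Lambda\ge1$ and $R>0$ there are $r,C>0$ and $\alpha\in(0,1)$ such that $[u]_{C^\alpha(B_r)}\le C$ for all time independent solutions of equations \eqref{eq} in $B_R$ with $f=0$ and $|u|\le1$ in $\R^N$.
\end{itemize}
\end{theorem}

Hence \eqref{H}, (i), (ii) and the estimate of Theorem \ref{thm1} are equivalent. In particular, a H\"older estimate for the stationary equation with constant coefficients always implies one for the parabolic equation with measurable coefficients. To our knowledge this is new even for linear stationary equations. Condition \eqref{H} covers, for instance, the following situations.
\begin{itemize}
\item[(a)] $n=N$ and $\nu$ is arbitrary. This contains the equation of \cite{FSZ,SZ}.
\item[(b)] $n=0$ and $\nu\ge c|h|^{-N-sp}dh$ near the origin, with no upper bound other than \eqref{levy}. More generally, \eqref{H} survives the addition of any L\'evy measure, even one that dominates at small scales. So the phenomenon of \cite{BBCK} cannot occur for kernels comparable to a translation invariant one, however far apart the two orders are.
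\item[(c)] The diffusion is local in $x_1,\dots,x_n$ and fractional in the other variables.
\item[(d)] $n=0$ and $\nu$ is the symmetrized image of $r^{-1-\epsilon}dr$ under $(0,1)\ni r\mapsto(r,r^2,\dots,r^N)$, where $0<\epsilon<p$. To check \eqref{H}, integrate over $0<r<r_\xi$, where $\sum_i|\xi_i|r_\xi^i=1$. This gives $\Psi(\xi)\ge cr_\xi^{-\epsilon}\ge c|\xi|^{\epsilon/N}$ for large $|\xi|$.
\end{itemize}

The same method gives two further results.

\begin{theorem}[Continuity]\label{thm3}
Let $1<p<\infty$ and suppose that, for some $q>p$,
\begin{equation}\label{S}
\|g\|_{L^q}^p\le C\big(\E(g)+\|g\|_{L^p}^p\big)\qquad\text{for all }g\in C_0^\infty(\R^N).
\end{equation}
Then every weak solution of \eqref{eq} has a representative which is continuous in $\Omega\times\operatorname{int}I$.
\end{theorem}

\begin{theorem}[Liouville property]\label{thm4}
Let $1<p<\infty$. Assume \eqref{H} and $\int_{\{|h|>1\}}|h|^{\epsilon}\,\nu(dh)<\infty$ for some $\epsilon>0$. Then every bounded weak solution of \eqref{eq} in $\R^N\times(-\infty,0]$ with $f=0$ is constant.
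\end{theorem}

The Harnack inequality fails in this generality \cite{BC}, and we do not use any Poincar\'e inequality. In place of balls we use sublevel sets of the length functions $x\mapsto\|D_xg\|_{L^p}$, which turn an integral bound on the energy of $g$ into a pointwise bound for a cut-off function. We work only at scales where the Faber--Krahn profile behaves well, and a positive proportion of the scales are of this kind. The central step is Lemma \ref{adapt}. Given a function of very small energy, it produces a cut-off function of \emph{bounded} cost on whose support the given function is almost constant. We apply it to the logarithm of the solution.

Several ingredients are borrowed. Length functions of this type are familiar from the Gleason lemmas \cite{Tao} and from Tessera's work on isoperimetric profiles of groups \cite{Tes}. The selection of good scales from polynomial growth goes back to Gromov \cite{Gr}. That a Faber--Krahn inequality forces a lower volume bound was observed by Carron \cite{Car}. Lemma \ref{sub} uses maximal dissociated sets, a standard tool of additive combinatorics \cite{TV}. The energy estimates follow \cite{DKP,FSZ}, and the exponential change of time in Section \ref{sec5} is that of DiBenedetto--Gianazza--Vespri \cite{DGV}.

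Section \ref{sec2} contains the notation and the functional inequalities, and Section \ref{sec3} the energy estimates. The adapted cut-off functions are built in Section \ref{sec4}. Theorems \ref{thm1}, \ref{thm3} and \ref{thm4} are proved in Section \ref{sec5}, and Theorem \ref{thm2} in Section \ref{sec6}.

\section{Preliminaries}\label{sec2}

We fix the notation, introduce the objects that replace balls, and derive from \eqref{H} the inequalities needed later.

\subsection{Notation}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^N)$ and set
\[
\Gamma(g)(x):=\sum_{i=1}^n|\partial_ig(x)|^p+\int|D_hg(x)|^p\,\nu(dh),\qquad\text{so that}\quad\E(g)=\int\Gamma(g)\,dx.
\]
Let $\mathcal X$ be the space of bounded, compactly supported functions with $\E(g)<\infty$. The measure $dx\,\nu(dh)$ is invariant under $(x,h)\mapsto(x+h,-h)$. In particular, our integrals do not change when a function is modified on a Lebesgue null set, even if $\nu$ is singular.

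A \emph{cut-off function} is a continuous, compactly supported $\zeta:\R^N\to[0,1]$ with $\Gamma(\zeta)\in L^\infty$. By the invariance just mentioned,
\begin{equation}\label{cut}
\E(\zeta)\le2\|\Gamma(\zeta)\|_\infty\,|\{\zeta>0\}|.
\end{equation}

For fixed $n,\nu,\Lambda$, the class of equations \eqref{eq} is preserved by translations and by $u\mapsto c\pm u$. It is also preserved by $u\mapsto M^{-1}u(x,M^{2-p}t)$, which multiplies $f$ by $M^{1-p}$.

We shall also truncate solutions. Let $u$ be a solution in $O\times I$, let $O\subset O'$, and suppose that $m_-\le u\le m_+$ in $O'\times I$. Then $\bar u=\min\{\max\{u,m_-\},m_+\}$ is a solution in $O\times I$ with a right-hand side $\bar f$ satisfying
\begin{equation}\label{trunc}
|\bar f-f|(x,t)\le\Lambda\int_{\{x+h\notin O'\}}|D_hu(x,t)|^{p-1}\,\nu(dh),
\end{equation}
provided this integral is bounded on $O\times I$. Indeed, for $x\in O$ the number $D_h\bar u(x,t)$ lies between $0$ and $D_hu(x,t)$, and equals the latter if $x+h\in O'$.

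\subsection{Gauges}
A \emph{gauge} is a continuous even function $\rho:\R^N\to[0,\infty)$ with $\rho(0)=0$ and $\rho(x+y)\le\rho(x)+\rho(y)$. Its cost $\NN(\rho)$ is defined by
\[
\NN(\rho)^p:=\sum_{i=1}^n\sup_{r\ne0}\frac{\rho(re_i)^p}{|r|^p}+\int\rho(h)^p\,\nu(dh).
\]
The functional $\NN$ is monotone, positively homogeneous and subadditive. Since $|D_h\rho|\le\rho(h)$, we have
\begin{equation}\label{lip}
\Gamma(F\circ\rho)\le\operatorname{Lip}(F)^p\,\NN(\rho)^p\quad\text{a.e.}
\end{equation}
for every Lipschitz function $F$. The simplest gauges are $\rho^r(x):=\min\{|x|/r,1\}$. By \eqref{levy}, $\NN(\rho^r)$ is finite and tends to $0$ as $r\to\infty$.

\begin{lemma}\label{gauge}
Let $g\in\mathcal X$. Then $\rho_g(x):=\|D_xg\|_p$ is a gauge and $\NN(\rho_g)^p\le\E(g)$. If $\|g\|_p=1$, then $\{\rho_g<1/2\}$ is bounded and
\[
|\{\rho_g<1/2\}|\le2^p\,|\{g\ne0\}|.
\]
\end{lemma}

\begin{proof}
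Translations are isometries of $L^p$ and act continuously, and $\|D_{re_i}g\|_p\le|r|\|\partial_ig\|_p$ for $i\le n$. This gives the first claim. Let $E=\{g\ne0\}$. If $\rho_g(x)<1/2$, then $\int_E|g(y+x)|^pdy\ge2^{-p}$. This fails for large $|x|$, and the integral of the left-hand side with respect to $x$ equals $|E|$.
\end{proof}

The first claim holds, with the same proof, for $G\in L^p(\R^N\times Y)$, where $(Y,\pi)$ is a probability space. In that case $x\mapsto\|D_xG\|_{L^p(\R^N\times Y)}$ is a gauge whose cost is at most $(\int_Y\E(G(\cdot,y))\,d\pi)^{1/p}$.

\subsection{Sobolev inequalities}
For $p=2$ the next lemma is immediate from Plancherel's theorem. For other $p$ it needs an argument.

\begin{lemma}\label{sub}
Assume \eqref{H} and let $0<\sigma<s$. Then
\begin{equation}\label{subell}
\|D_xg\|_p\le C|x|^\sigma\big(\E(g)+\|g\|_p^p\big)^{1/p}\qquad\text{for all }g\in\mathcal X,\ x\in\R^N,
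\end{equation}
where $C$ depends on $N,p,s,\sigma,c_*$ and an upper bound for the integral in \eqref{levy}.
\end{lemma}

\begin{proof}
Let $\E(g)+\|g\|_p^p=1$ and $\rho=\rho_g+\rho^1$, so that $\NN(\rho)\le C$. Let $R$ be large and $\mathcal A=\{R\le|\xi|\le4R\}$.

\textbf{Step 1.} The gauge $\psi_\xi(x)=|e^{\mathrm i\xi\cdot x}-1|$ satisfies $\NN(\psi_\xi)=\Psi(\xi)^{1/p}\ge cR^s$ for $\xi\in\mathcal A$. Since $\NN$ is monotone, there is $h$ with $\psi_\xi(h)>c'R^s\rho(h)$. Let $\phi\in(0,\pi]$ be the distance from $\xi\cdot h$ to $2\pi\mathbb Z$, so that $\psi_\xi(h)\le\phi$, and let $k=\lfloor\pi/\phi\rfloor$. Then $k\phi\in[\pi/2,\pi]$. Hence $\psi_\xi(kh)\ge1$ and $\rho(kh)\le k\rho(h)\le C_1R^{-s}$.

Put $H=\{\rho\le C_1R^{-s}\}$, which lies in $B_1$ for large $R$. We have shown that for every $\xi\in\mathcal A$ there is $h\in H$ with $\psi_\xi(h)\ge1$.

\textbf{Step 2.} Consider families $h_1,\dots,h_l\in H$ whose $2^l$ subset sums are at mutual distance at least $1/(8R)$. Comparing volumes gives $2^l\le(16Rl+1)^N$, so $l\le C\log R$. Take such a family with $l$ maximal. Then every $h\in H$ is within distance $1/(8R)$ of some $\sum_j\epsilon_jh_j$ with $\epsilon_j\in\{-1,0,1\}$. By Step 1 and subadditivity, $\sum_j\psi_\xi(h_j)\ge1/2$ for all $\xi\in\mathcal A$. Consequently
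\[
\prod_{j=1}^l\Big|\frac{1+e^{\mathrm i\xi\cdot h_j}}2\Big|=\prod_{j=1}^l\Big(1-\frac{\psi_\xi(h_j)^2}4\Big)^{1/2}\le e^{-1/(32l)}\qquad\text{on }\mathcal A.
\]
Let $L=\lceil32l(N+1)\log R\rceil$, and let $\Pi$ be the convolution of the probability measures $(\delta_0+\delta_{h_j})/2$, each taken $L$ times. Then $|\widehat\Pi|\le R^{-N-1}$ on $\mathcal A$. On the support of $\Pi$ we have $|x|\le lL$ and $\rho(x)\le C_1lLR^{-s}$, where $lL\le C(\log R)^3$. In particular,
\[
\|g-\Pi*g\|_p\le C(\log R)^3R^{-s}.
\]

\textbf{Step 3.} Fix $\chi\in C_0^\infty(B_2)$ with $\chi=1$ on $B_1$. Define $\varphi$ by $\widehat\varphi(\xi)=\chi(\xi/2)-\chi(\xi)$, and let $\varphi_R=R^N\varphi(R\,\cdot)$, whose Fourier transform is supported in $\mathcal A$. Fourier inversion gives $\|\varphi_R*\Pi\|_\infty\le C/R$. Hence
\[
\|\varphi_R*\Pi\|_1\le\frac{C(lL+1)^N}R+\int_{\{|x|>1\}}|\varphi_R|\,dx\le\frac{C(\log R)^{3N}}R.
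\]
It follows that
\[
\|\varphi_R*g\|_p\le\|\varphi\|_1\|g-\Pi*g\|_p+\|\varphi_R*\Pi\|_1\le CR^{-\sigma}.
\]
After enlarging $C$, this holds for all $R\ge1$. By Bernstein's inequality, a function $F$ with spectrum in $B_{4R}$ satisfies $\|D_xF\|_p\le C\min\{1,R|x|\}\|F\|_p$. Applying this to each term of $g=\check\chi*g+\sum_{j\ge0}\varphi_{2^j}*g$ and summing, we obtain \eqref{subell}.
\end{proof}

For $\lambda>0$ we define the Faber--Krahn profile
\[
V(\lambda):=\inf\big\{|\{g\ne0\}|:\ g\in\mathcal X,\ \|g\|_p=1,\ \E(g)\le\lambda\big\}.
\]
It is nonincreasing. Testing with the dilates of a fixed bump function shows that
\begin{equation}\label{Vup}
V(\lambda)\le|B_r|\qquad\text{whenever }\lambda\ge C(N,p)\,\NN(\rho^r)^p.
\end{equation}
In particular $V$ is finite. Under either \eqref{H} or \eqref{S} there is $d>1$ such that
\begin{equation}\label{Vlow}
V(\lambda)\ge c\lambda^{1-d}\qquad\text{for }\lambda\ge1.
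\end{equation}
Indeed, assume \eqref{H} and fix $\sigma=s/2$ from now on. If $g$ is admissible for $V(\lambda)$, then $\{\rho_g<1/2\}$ contains a ball of radius $c\lambda^{-1/(\sigma p)}$ by \eqref{subell}. Lemma \ref{gauge} gives \eqref{Vlow} with $d=1+N/(\sigma p)$. Inequality \eqref{S} extends to $\mathcal X$ by mollification, and then H\"older's inequality gives \eqref{Vlow} with $d=1+q/(q-p)$.

Until the end of Section \ref{sec5} we assume \eqref{Vlow}. We call $\lambda>0$ a \emph{regular scale} if
\[
V(K\lambda)\ge(2K)^{-d}\,V(\lambda)\qquad\text{for all }K\ge1.
\]

\begin{lemma}\label{FK}
If $\lambda$ is a regular scale, then for all $g\in\mathcal X$,
\[
\|g\|_p^p\le2\Big(\frac{|\{g\ne0\}|}{V(\lambda)}\Big)^{1/d}\big(\lambda^{-1}\E(g)+\|g\|_p^p\big).
\]
\end{lemma}

\begin{proof}
Let $\|g\|_p=1$ and $K=1+\E(g)/\lambda$. Then $|\{g\ne0\}|\ge V(K\lambda)\ge(2K)^{-d}V(\lambda)$.
\end{proof}

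\begin{lemma}\label{scales}
Let $m\ge1$ and $i_0\ge0$ be integers. There are regular scales $\lambda_j$, $j\ge0$, with
\[
\lambda_0\ge2^{i_0},\qquad\lambda_{j+1}\ge2^m\lambda_j,\qquad\lambda_j\le C2^{dmj}.
\]
Here $C$ depends only on $d$, $i_0$, the constant in \eqref{Vlow} and an upper bound for $V(2^{i_0})$. If $\lambda^dV(\lambda)\to0$ as $\lambda\to0$, the sequence extends to regular scales $\lambda_j$, $j\in\mathbb Z$, with $\lambda_{j+1}\ge2^m\lambda_j$.
\end{lemma}

\begin{proof}
For $i\in\mathbb Z$ put $b_i=\log_2V(2^i)+di$. Then $b_{i+1}\le b_i+d$, and $b_i\ge i-C$ for $i\ge0$. For $y\in\R$ let $i(y)$ be the largest $i$ with $b_i\le y$, if there is one. Then
\[
i(y)\le\max\{0,y+C\},\qquad i(y+dm)\ge i(y)+m.
\]
Moreover $b_{i(y)+l}\ge b_{i(y)}$ for all $l\ge0$. Given $K\ge1$, choose $l$ with $K\le2^l<2K$. For $\lambda=2^{i(y)}$ we get $V(K\lambda)\ge V(2^l\lambda)\ge2^{-dl}V(\lambda)$, so $\lambda$ is regular. Now take $\lambda_j=2^{i(y_j)}$ with $y_j=b_{i_0}+dmj$. Under the last assumption of the lemma, $i(y)$ exists for every $y$.
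\end{proof}

\section{Energy estimates}\label{sec3}

Here we prove a Caccioppoli inequality and a logarithmic estimate in which the cut-off function enters only through $\Gamma(\zeta)$. Throughout this section, $w$ is a weak solution in $O\times[t_1,t_2]$ which is bounded and nonnegative in $\R^N\times[t_1,t_2]$, and $\zeta$ is a cut-off function supported in the open set $O$. Constants depend only on $N,p,\Lambda$.

Let $F$ and $\vartheta=\vartheta(t)$ be Lipschitz functions and let $\Phi'=F$. Then
\begin{equation}\label{test}
\int\Phi(w)\zeta^p\vartheta\,dx\Big|_{t_1}^{t_2}+\int_{t_1}^{t_2}\vartheta\,\mathcal B_t\big(w,F(w)\zeta^p\big)\,dt=\int_{t_1}^{t_2}\!\!\int\big(\Phi(w)\vartheta'+fF(w)\vartheta\big)\zeta^p\,dxdt.
\end{equation}
The usual justification applies. On functions supported in a fixed compact subset of $O$, the functional $\varphi\mapsto\int\mathcal B_t(w,\varphi)\,dt$ is bounded with respect to $(\int\E(\varphi)\,dt)^{1/p}$. Mollification commutes with $\partial_i$ and $D_h$, so we may test with bounded, compactly supported functions of finite energy that are Lipschitz in time. If $\vartheta$ vanishes near $t_1$ and $t_2$, we test with $(F(w_\epsilon)\zeta^p\vartheta)_\epsilon$, where the subscript denotes an even mollification in time. These functions have bounded energy and converge in $L^p$ to $F(w)\zeta^p\vartheta$. Hence they converge weakly in energy, and \eqref{test} follows. Continuity in $L^2$ then gives \eqref{test} for general $\vartheta$.

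\begin{lemma}[Caccioppoli-type inequality]\label{cacc}
Let $k,\mu>0$, $\Gamma(\zeta)\le\mu$, $f\ge-\mu k^{p-1}$ and $0\le\vartheta\le1$. Then $v=(k-w)_+$ satisfies
\[
\int v^2\zeta^p\vartheta\,dx\Big|_{t_1}^{t_2}+c\int_{t_1}^{t_2}\vartheta\,\E(v\zeta)\,dt\le C\int_{t_1}^{t_2}\big(\mu k^p+k^2|\vartheta'|\big)\,|\{v(\cdot,t)\zeta>0\}|\,dt.
\]
\end{lemma}

\begin{proof}
We use \eqref{test} with $F(w)=-v$ and $\Phi(w)=v^2/2$, noting that $0\le v\le k$ and $-fv\le\mu k^p$. By \eqref{A} and Young's inequality, the local integrand is at least $c|\nabla'(v\zeta)|^p-Cv^p|\nabla'\zeta|^p$.

For the nonlocal part, label the points $x$ and $x+h$ by $1$ and $2$ in such a way that $w_1\le w_2$. Up to the factor $a/2$, the integrand is
\[
X=(w_2-w_1)^{p-1}(v_1\zeta_1^p-v_2\zeta_2^p).
\]
If $w_2\ge k$, then $v_2=0$ and $X\ge|v_1\zeta_1-v_2\zeta_2|^p$. If $w_2<k$, then $w_2-w_1=v_1-v_2$ and, with $\bar\zeta=\max\{\zeta_1,\zeta_2\}$,
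\[
v_1\zeta_1^p-v_2\zeta_2^p\ge(v_1-v_2)\bar\zeta^p-pk\bar\zeta^{p-1}|\zeta_1-\zeta_2|.
\]
Young's inequality gives $X\ge c|v_1\zeta_1-v_2\zeta_2|^p-Ck^p|\zeta_1-\zeta_2|^p$. In this case $v_1,v_2>0$, so the last term vanishes unless one of the two points lies in $\{v\zeta>0\}$. Its integral is therefore at most $Ck^p\mu|\{v\zeta>0\}|$.
\end{proof}

\begin{lemma}[Logarithmic estimate]\label{log}
Let $0<k<1$, $\Gamma(\zeta)\le\mu$ and $f\ge-\mu k^{p-1}$. If $\zeta=1$ on an open set $U$, then $\ell=\log(\min\{w,1\}+k)$ satisfies
\[
\int_{t_1}^{t_2}\E_U(\ell)\,dt\le C|\{\zeta>0\}|\Big(\mu(t_2-t_1)+\max\{1,k^{2-p}\}\log\frac2k\Big).
\]
\end{lemma}

\begin{proof}
We use \eqref{test} with $\vartheta=1$, $F(w)=(\min\{w,1\}+k)^{1-p}-(1+k)^{1-p}$ and $\Phi(0)=0$. Then $-fF(w)\le\mu$ and
\[
0\le\Phi(w)\le\int_k^2z^{1-p}\,dz\le2\max\{1,k^{2-p}\}\log\frac2k.
\]
By \eqref{cut}, it suffices to show that $-\mathcal B_t(w,F(w)\zeta^p)\ge c\,\E_U(\ell)-C\E(\zeta)$.

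The local integrand on the left is at least $c|\nabla'\ell|^p\zeta^p-C|\nabla'\zeta|^p$ by Young's inequality. With the labelling used above, and for $w_1<w_2$, the nonlocal integrand is $a/2$ times
\[
X=(w_2-w_1)^{p-1}\big(F(w_1)\zeta_1^p-F(w_2)\zeta_2^p\big).
\]
As functions of $w$, we have $-F'=(p-1)(\ell')^p$. So if $\zeta_1=\zeta_2=1$, H\"older's inequality gives $X\ge(p-1)|\ell_1-\ell_2|^p$.

For all other pairs we claim that $X\ge-|\zeta_1-\zeta_2|^p$. If $w_2\ge1$ or $\zeta_1\ge\zeta_2$, then $X\ge0$. Otherwise the constant in $F$ contributes a nonnegative amount to $X$, and the claim follows from
\[
\frac{\zeta_2^p}{(w_2+k)^{p-1}}\le\frac{\zeta_1^p}{(w_1+k)^{p-1}}+\frac{(\zeta_2-\zeta_1)^p}{(w_2-w_1)^{p-1}}.
\]
This discrete Picone inequality (cf.\ \cite{BF}) is H\"older's inequality for a sum of two terms.
\end{proof}

\section{Lower bounds and adapted cut-off functions}\label{sec4}

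In this section $\lambda$ is a regular scale and $V=V(\lambda)$. Unless stated otherwise, constants depend only on $N,p,\Lambda,d$ and on the parameters displayed. They never depend on $\lambda$.

\begin{lemma}[De Giorgi-type lemma]\label{DG}
For every $K\ge1$ there is $\beta(K)>0$ with the following property. Let $w$ and $\zeta$ be as in Section \ref{sec3}, and let $k>0$ and $\Theta=k^{2-p}/\lambda$. Suppose that $\Gamma(\zeta)\le K^p\lambda$, $f\ge-\lambda k^{p-1}$ and
\[
\int_{t_1}^{t_2}|\{w(\cdot,t)<k,\ \zeta>0\}|\,dt\le\beta(K)V\Theta.
\]
Then $w(\cdot,t)\ge k/2$ a.e.\ in $\{\zeta>1/2\}$
\begin{itemize}
\item[(a)] for all $t$ with $t_1+\Theta/K\le t\le t_2$;
\item[(b)] for all $t\in[t_1,t_2]$, if in addition $w(\cdot,t_1)\ge k$ a.e.\ in $\{\zeta>0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling we may take $k=1$. Let $r_j=\frac12-2^{-j-1}$ and
\[
v_j=(1-r_j-w)_+,\qquad\zeta_j=\min\{1,2^{j+2}(\zeta-r_j)_+\},\qquad E_j(t)=\{v_j(\cdot,t)\zeta_j>0\}.
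\]
In case (a), let $I_j=[t_1+r_j/(K\lambda),t_2]$, and let $\vartheta$ increase linearly from $0$ to $1$ on $I_j\setminus I_{j+1}$ and equal $1$ on $I_{j+1}$. In case (b), let $I_j=[t_1,t_2]$ and $\vartheta=1$. Set $Y_j=\lambda V^{-1}\int_{I_j}|E_j(t)|\,dt$. This sequence is nonincreasing and $Y_0\le\beta(K)$.

Lemma \ref{cacc} with $\mu=(2^{j+2}K)^p\lambda$ gives
\begin{equation}\label{DG1}
\sup_{I_{j+1}}\int v_j^2\zeta_j^p\,dx+\int_{I_{j+1}}\E(v_j\zeta_j)\,dt\le C2^{pj}VY_j.
\end{equation}
On $E_{j+1}(t)$ we have $\zeta_j=1$ and $v_j\ge2^{-j-2}$. Hence $|E_{j+1}(t)|\le C2^{(p+2)j}VY_j$ for $t\in I_{j+1}$. Lemma \ref{FK}, applied to $v_{j+1}\zeta_{j+1}$, yields
\[
2^{-p(j+3)}|E_{j+2}(t)|\le2\Big(\frac{|E_{j+1}(t)|}V\Big)^{1/d}\big(\lambda^{-1}\E(v_{j+1}\zeta_{j+1})+|E_{j+1}(t)|\big).
\]
Integrating over $I_{j+2}$ and using \eqref{DG1} for $j+1$, we find $Y_{j+2}\le Cb^jY_j^{1+1/d}$ with $b=b(p,d)>1$. If $\beta(K)$ is small, induction gives $Y_{2j}\le b^{-2dj}\beta(K)\to0$. This proves the lower bound for a.e.\ time in question, and continuity in $L^2$ extends it to every such time.
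\end{proof}

\begin{corollary}\label{vol}
If $\zeta$ is a cut-off function with $\zeta(0)=1$ and $\Gamma(\zeta)\le K^p\lambda$, where $K\ge1$, then
\[
|\{\zeta>0\}|\ge\beta(K)V\qquad\text{and}\qquad\int\zeta^p\,dx\ge2^{-p}\beta(2K)V.
\]
\end{corollary}

\begin{proof}
If the first inequality failed, Lemma \ref{DG}(a) would apply to $w\equiv0$ with $k=1$ and $t_2-t_1=1/\lambda$. The nonempty open set $\{\zeta>1/2\}$ would then be a null set. For the second inequality, apply the first to $(2\zeta-1)_+$.
\end{proof}

We say that a gauge $\rho$ is \emph{$K$-admissible} at the scale $\lambda$ if $\NN(\rho)\le K\lambda^{1/p}$ and the set $\{\rho<1\}$ is bounded, with measure at most $2^{p+1}V$.

\begin{lemma}\label{ball}
Assume \eqref{H}. If $\rho$ is $K$-admissible, then $\{\rho<1\}$ contains the ball of radius $c(1+\lambda)^{-1/(\sigma p)}$ centered at $0$. Here $c$ depends also on $K$, $\sigma$ and the constant in \eqref{subell}.
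\end{lemma}

\begin{proof}
Let $g=(1-2\rho)_+$. By \eqref{cut}, \eqref{lip} and Corollary \ref{vol}, $\E(g)\le C\lambda V\le C\lambda\|g\|_p^p$. For $x$ in the stated ball, \eqref{subell} gives $\|D_xg\|_p<\|g\|_p$. Thus $g(y)g(x+y)>0$ for some $y$, and $\rho(x)\le\rho(x+y)+\rho(y)<1$.
\end{proof}

The next lemma takes the place of the Poincar\'e inequality. It is essential that the bound for $\Gamma(\zeta)$ in it does not depend on $\delta$.

\begin{lemma}[Adapted cut-off function]\label{adapt}
For every $\delta\in(0,1)$ there are $\gamma(\delta)>0$ and $K(\delta)\ge1$ with the following property. Let $\rho$ be a $3$-admissible gauge and $U=\{\rho<1/2\}$. Let $(Y,\pi)$ be a probability space and $g:U\times Y\to[0,1]$ a measurable function with
\[
\int_Y\E_U(g(\cdot,y))\,d\pi\le\gamma\lambda V.
\]
Then there are a cut-off function $\zeta$ supported in $U$, a $K$-admissible gauge $\rho'\ge\rho$ and a measurable function $\bar g:Y\to[0,1]$ such that
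\begin{gather}
\zeta(0)=1,\qquad\Gamma(\zeta)\le25^p\lambda,\qquad\zeta>3/4\ \text{ on }\{\rho'<1\},\label{ad1}\\
\int_Y\int_{\{\zeta>0\}}|g(x,y)-\bar g(y)|^p\,dx\,d\pi\le(5\delta)^pV.\label{ad2}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1: a large set of almost periods.} Let $\chi=\min\{1,(3-8\rho)_+\}$ and $G=\chi g$, extended by zero. Then $G=g$ on $\{\rho<1/4\}\times Y$. We shall take $\gamma\le1$, so \eqref{cut} and \eqref{lip} give
\[
\int_Y\E(G)\,d\pi\le2^p\int_Y\E_U(g)\,d\pi+2^p\E(\chi)\le C\lambda V.
\]
Hence the gauge $\rho_1(x)=V^{-1/p}\|D_xG\|_{L^p(\R^N\times Y)}$ has $\NN(\rho_1)\le C\lambda^{1/p}$. Let
\[
B=\{8\rho+\rho_1/\delta<1\}.
\]
Corollary \ref{vol}, applied to $(1-8\rho-\rho_1/\delta)_+$, shows that $|B|\ge bV$ for some $b=b(\delta)\in(0,1)$ which does not depend on $\gamma$. We now fix $\gamma=b\delta^p$.

\textbf{Step 2: averaging.} Define
\[
H(x,y)=\frac1{|B|}\int_BG(x+z,y)\,dz,\qquad\bar g=H(0,\cdot),\qquad\psi(x)=\|H(x,\cdot)-\bar g\|_{L^p(Y)}.
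\]
Since $\rho_1<\delta$ on $B$, Minkowski's inequality gives
\begin{equation}\label{HG}
\|H-G\|_{L^p(\R^N\times Y)}\le\delta V^{1/p}.
\end{equation}
By Jensen's inequality, for all $x$ and $h$,
\begin{equation}\label{Dpsi}
|D_h\psi(x)|^p\le\frac1{bV}\int_Y\int_{x+B}|D_hG(z,y)|^p\,dz\,d\pi\le\frac{\rho_1(h)^p}b.
\end{equation}
Thus $\psi$ is continuous, it is Lipschitz in $x_1,\dots,x_n$, and $\psi\le b^{-1/p}\rho_1$.

Let $W=\{\rho<1/8\}$. If $x,x+h\in W$ and $z\in x+B$, then both $z$ and $z+h$ lie in $\{\rho<1/4\}$, where $G=g$. We integrate the first inequality of \eqref{Dpsi} with respect to $\nu$. We also use it for $h=re_i$ with $r\to0$, recalling that $r^{-1}D_{re_i}G\to\partial_iG$ in $L^p$. For a.e.\ $x\in W$ this yields
\begin{equation}\label{small}
\sum_{i=1}^n|\partial_i\psi(x)|^p+\int_{\{x+h\in W\}}|D_h\psi(x)|^p\,\nu(dh)\le\frac1{bV}\int_Y\E_U(g)\,d\pi\le\delta^p\lambda.
\end{equation}

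\textbf{Step 3: the cut-off function.} Set
\[
\zeta=(1-8\rho-\psi/\delta)_+,\qquad\rho'=32\rho+4\delta^{-1}b^{-1/p}\rho_1.
\]
If $x$ and $x+h$ lie in $W$, then $|D_h\zeta(x)|\le8\rho(h)+|D_h\psi(x)|/\delta$. If one of the two points lies outside $W$, then $\zeta$ vanishes there, and at the other point $\zeta\le(1-8\rho)_+\le8\rho(h)$. By \eqref{small} and Minkowski's inequality,
\[
\Gamma(\zeta)^{1/p}\le8\NN(\rho)+\lambda^{1/p}\le25\lambda^{1/p}.
\]
The other statements in \eqref{ad1} follow from $\zeta\ge1-\rho'/4$, and $\rho'$ is $K(\delta)$-admissible.

On $\{\zeta>0\}$ we have $G=g$ and $\psi<\delta$. By \eqref{HG}, the $p$-th root of the left-hand side of \eqref{ad2} is at most $\delta V^{1/p}+\delta(2^{p+1}V)^{1/p}\le5\delta V^{1/p}$.
\end{proof}

\section{Local H\"older continuity}\label{sec5}

We first reduce the oscillation at a single regular scale, and then iterate along the scales of Lemma \ref{scales}.

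\begin{proposition}\label{red}
There are $\varepsilon,\eta\in(0,1/2]$ and $T,K\ge1$, depending only on $N,p,\Lambda,d$, with the following property. Let $\lambda$ be a regular scale and $\rho$ a gauge with $\NN(\rho)\le\lambda^{1/p}$. Let $u$ be a weak solution in $\{\rho<1\}\times[-T/\lambda,0]$ with $|f|\le\varepsilon\lambda$, and suppose that $0\le u\le1$ in $\R^N\times[-T/\lambda,0]$. Then there is a gauge $\rho'\ge\rho$, which is $K$-admissible at the scale $\lambda$, such that
\[
\essosc_{\{\rho'<1\}\times[-\eta/\lambda,0]}u\le1-\eta.
\]
\end{proposition}

\begin{proof}
Let $V=V(\lambda)$. Choose $g_0\in\mathcal X$ with $\|g_0\|_p=1$, $\E(g_0)\le\lambda$ and $|\{g_0\ne0\}|\le2V$. By Lemma \ref{gauge}, $\hat\rho=\rho+2\rho_{g_0}$ is $3$-admissible. Put $U=\{\hat\rho<1/2\}$, $u^1=u$ and $u^2=1-u$.

\textbf{Step 1: propagation in measure.} Let $\zeta$ be any cut-off function supported in $U$ with $\zeta(0)=1$ and $\Gamma(\zeta)\le25^p\lambda$. By Corollary \ref{vol}, $Z:=\int\zeta^pdx\ge c_1V$. Given $t_*\in[-T/\lambda,0)$, there is $\iota\in\{1,2\}$ with
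\begin{equation}\label{alt}
\int_{\{u^\iota(\cdot,t_*)<1/2\}}\zeta^p\,dx\le Z/2.
\end{equation}
Let $0<l\le1/2$ and $\varepsilon\le l^{p-1}$. For $t\in[t_*,0]$, Lemma \ref{cacc} with $\vartheta=1$ gives
\[
\int\big(1-u^\iota(x,t)/l\big)_+^2\zeta^p\,dx\le Z/2+C\lambda l^{p-2}(t-t_*)V.
\]
Fix $c_0\in(0,1)$ with $Cc_0\le c_1/8$. If $\lambda l^{p-2}(t-t_*)\le c_0$, the right-hand side is at most $5Z/8$. The integral of $\zeta^p$ over $\{u^\iota(\cdot,t)\le l/8\}$ is then at most $40Z/49$. Therefore
\begin{equation}\label{prop}
|\{u^\iota(\cdot,t)>l/8,\ \zeta>0\}|\ge c_1V/6\qquad\text{if }\lambda l^{p-2}(t-t_*)\le c_0.
\end{equation}
We set $K_0=\max\{50,2/c_0\}$ and $\beta=\beta(K_0)$.

\textbf{Step 2: change of time.} Let $k\in(0,1/32)$ be a number to be fixed in Step 3, and let $S=c_0\max\{1,k^{2-p}\}/\lambda$. Define $\kappa=0$ if $p=2$, and otherwise define $\kappa>0$ by
\[
\frac1{\kappa|p-2|}=\begin{cases}c_0,&p>2,\\ \min\{c_0,\,2^{-p-1}\beta(k/2)^{2-p}\},&p<2.\end{cases}
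\]
For $\tau\ge0$ put
\[
\theta(\tau)=\tfrac12e^{-\kappa\lambda\tau},\qquad t(\tau)=t_*+\int_0^\tau\theta(\tau')^{2-p}\,d\tau'.
\]
We choose $t_*<0$ so that $t(S)=0$ if $p\ge2$, and $t(\infty)=0$ if $p<2$. The numbers
\[
T=\max\{1,\lambda|t_*|\},\qquad\varepsilon=\min\big\{\tfrac12,(k\theta(S)/2)^{p-1}\big\}
\]
do not depend on $\lambda$.

For $\iota=1,2$, the function $w^\iota(x,\tau)=u^\iota(x,t(\tau))/\theta(\tau)$ is bounded and nonnegative on $\R^N\times[0,S]$. It solves an equation of the form \eqref{eq} in $\{\rho<1\}\times[0,S]$, with the same $n,\nu,\Lambda$ and with the bounded right-hand side
\[
\pm\theta^{1-p}f+\kappa\lambda w^\iota\ge-\lambda k^{p-1}.
\]
Only this lower bound enters the estimates for $w^\iota$, so they do not depend on $\kappa$.

We apply \eqref{prop} at $t=t(\tau)$, with $l=\theta(\tau)$ if $p\ge2$ and $l=1/2$ if $p<2$. The quantity $\lambda l^{p-2}(t(\tau)-t_*)$ is at most $1/(\kappa|p-2|)\le c_0$ if $p\ne2$, and at most $\lambda S=c_0$ if $p=2$. Since $l\ge\theta(\tau)$, for $\zeta$ and $\iota$ as in Step 1 we obtain
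\begin{equation}\label{prop2}
|\{w^\iota(\cdot,\tau)>1/8,\ \zeta>0\}|\ge c_1V/6\qquad\text{for all }\tau\in[0,S].
\end{equation}

\textbf{Step 3: choice of the cut-off function.} Let $L=\log(1/(16k))$ and
\[
g^\iota=\min\Big\{1,\ \frac1L\Big(\log\frac{\min\{w^\iota,1\}+k}{2k}\Big)_+\Big\},\qquad\iota=1,2.
\]
Then $g^\iota=0$ where $w^\iota\le k$, and $g^\iota=1$ where $w^\iota\ge1/8$. Lemma \ref{log}, with the cut-off function $\min\{1,(3-4\hat\rho)_+\}$, gives
\[
\frac1S\int_0^S\E_U(g^\iota)\,d\tau\le C\,\frac{\log(2/k)}{L^p}\,\lambda V.
\]
Given $\delta\in(0,1)$, we fix $k$ so small that the right-hand side is at most $\gamma(\delta)\lambda V$. This is possible because $p>1$.

Now apply Lemma \ref{adapt} to $\hat\rho$ and to both functions at once, taking $Y=[0,S]\times\{1,2\}$ with its normalized measure. We obtain $\zeta$, $\rho'$ and functions $\bar g^\iota(\tau)$. For this $\zeta$ we choose $\iota$ according to \eqref{alt}, and we write $w,g,\bar g$ for $w^\iota,g^\iota,\bar g^\iota$.

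For each $\tau$, one of the values $0$ and $1$ is at distance at least $1/2$ from $\bar g(\tau)$. By \eqref{prop2} and $|\{\zeta>0\}|\le2^{p+1}V$,
\begin{align*}
\int_{\{\zeta>0\}}|g-\bar g|^p\,dx&\ge2^{-p}\min\big\{|\{w<k,\ \zeta>0\}|,\ c_1V/6\big\}\\
&\ge c\,|\{w<k,\ \zeta>0\}|.
\end{align*}
Hence \eqref{ad2} gives
\[
\int_0^S|\{w(\cdot,\tau)<k,\ \zeta>0\}|\,d\tau\le C_2\delta^pVS,
\]
where $C_2$ depends neither on $\delta$ nor on $k$. We take $\delta$ with $2C_2\delta^p\le\beta$. This determines $K=K(\delta)$, then $k$, and then $\kappa$, $T$ and $\varepsilon$.

\textbf{Step 4: pointwise bound.} Let $\Theta=k^{2-p}/\lambda$. The interval $[0,S]$ contains at least $S/(2c_0\Theta)$ nonoverlapping intervals of length $c_0\Theta$. On one of them, say $[\tau_0,\tau_1]$, the last integral is at most $\beta V\Theta$. Since $\Theta/K_0\le c_0\Theta/2$, Lemma \ref{DG}(a) gives
\begin{equation}\label{pos}
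w(\cdot,\tau)\ge k/2\quad\text{a.e.\ in }\{\zeta>1/2\},\qquad\text{for }\tfrac12(\tau_0+\tau_1)\le\tau\le\tau_1.
\end{equation}

If $p\ge2$, then $[\tau_0,\tau_1]=[0,S]$. Thus $u^\iota\ge k\theta(S)/2$ in $\{\zeta>1/2\}\times[t(S/2),0]$.

If $p<2$, let $k_1=k\theta(\tau_1)/2$. By \eqref{pos}, $u^\iota(\cdot,t(\tau_1))\ge k_1$ in $\{\zeta>1/2\}$. Also $\varepsilon\le k_1^{p-1}$, and the choice of $\kappa$ gives
\[
|\{\zeta>1/2\}|\,|t(\tau_1)|\le2^{p+1}V\,\frac{\theta(\tau_1)^{2-p}}{\kappa\lambda(2-p)}\le\beta V\,\frac{k_1^{2-p}}\lambda.
\]
So Lemma \ref{DG}(b) applies to $u^\iota$ on $[t(\tau_1),0]$, with the level $k_1$ and the cut-off function $(2\zeta-1)_+$. It yields $u^\iota\ge k\theta(S)/4$ in $\{\zeta>3/4\}\times[t(S),0]$.

In both cases the time interval has length a fixed multiple of $1/\lambda$. Since $\{\rho'<1\}\subset\{\zeta>3/4\}$, the proposition follows.
\end{proof}

With $\eta$ and $K$ as above, we put $\omega_j=2(1-\eta)^j$ for $j\ge-1$.

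\begin{lemma}\label{iter}
There is an integer $m\ge1$, depending only on $N,p,\Lambda,d$, with the following property. Let $\lambda_j$, $j\ge0$, be regular scales with $\lambda_{j+1}\ge2^m\lambda_j$, and let $T_j=\eta\omega_{j-1}^{2-p}/\lambda_j$. Let $u$ be a weak solution in $B_r\times[-T_0,0]$ such that
\[
|u|\le1\ \text{ in }\R^N\times[-T_0,0],\qquad|f|\le\lambda_0,\qquad\NN(\rho^r)^p\le\lambda_0.
\]
Then there are gauges $\rho^r=\rho_0\le\rho_1\le\cdots$, with $\rho_j$ $K$-admissible at the scale $\lambda_j$ for $j\ge1$, such that
\[
\essosc_{Q_j}u\le\omega_j,\qquad Q_j:=\{\rho_j<1\}\times[-T_j,0].
\]
\end{lemma}

\begin{proof}
We require $2^m\ge\max\{(2K)^p,2^pT/\eta\}$. This ensures that
\begin{equation}\label{nest}
T_{j+1}\le T\omega_j^{2-p}/\lambda_{j+1}\le T_j.
\end{equation}
The claim is clear for $j=0$. Suppose that $\rho_0,\dots,\rho_j$ have been found. Let $m_-=\essinf_{Q_j}u$, and let $\bar u$ be the truncation of $u$ to $[m_-,m_-+\omega_j]$. We estimate its right-hand side $\bar f$ in $\{\rho_j<1/2\}\times[-T_j,0]$ by means of \eqref{trunc}.

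Let $\rho_j(x)<1/2$ and $\rho_j(x+h)\ge1$, and let $i\le j$ be the first index with $\rho_i(x+h)\ge1$. Then $\rho_i(h)\ge1/2$. Outside a null set we also have $|D_hu(x,t)|\le\omega_{i-1}$, because both points lie in $Q_{i-1}$ if $i\ge1$, and because $|u|\le1$ if $i=0$. By Chebyshev's inequality, $\nu(\{\rho_i\ge1/2\})\le(2K)^p\lambda_i$. Since $\omega_{i-1}\le2^{j+1-i}\omega_j$ and $\lambda_i\le2^{-m(j+1-i)}\lambda_{j+1}$, we get
\begin{align*}
|\bar f|&\le\lambda_0+\Lambda(2K)^p\sum_{i=0}^j\omega_{i-1}^{p-1}\lambda_i\\
&\le2\Lambda(2K)^p\,\omega_j^{p-1}\lambda_{j+1}\sum_{l\ge1}2^{(p-1-m)l}\le\varepsilon\,\omega_j^{p-1}\lambda_{j+1},
\end{align*}
provided $m$ is large enough.

Moreover $\NN(2\rho_j)\le2K\lambda_j^{1/p}\le\lambda_{j+1}^{1/p}$. In view of \eqref{nest}, Proposition \ref{red} applies to
\[
\omega_j^{-1}\big(\bar u(x,\omega_j^{2-p}t)-m_-\big)
\]
with the gauge $2\rho_j$ and the scale $\lambda_{j+1}$. It provides $\rho_{j+1}\ge2\rho_j$ with $\essosc_{Q_{j+1}}\bar u\le\omega_{j+1}$. Finally, $\bar u=u$ on $Q_{j+1}\subset Q_j$.
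\end{proof}

We can now prove the regularity results.

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
Here $\sigma=s/2$ and $d=1+N/(\sigma p)$, so $\eta$ and $m$ depend only on $N,p,s,\Lambda$. By scaling we may assume that $M=1$. We truncate $u$ to $[-1,1]$. By \eqref{trunc}, we then have a solution in $B_R\times I$ with $|u|\le1$ everywhere and $|f|\le C(1+\nu(\{|h|\ge R\}))$.

Let $r=R/2$ and take the scales of Lemma \ref{scales}. We choose $i_0$ so large that $|f|\le2^{i_0}$, $\NN(\rho^r)^p\le2^{i_0}$ and $T_0\le r^p$, and also $V(2^{i_0})\le|B_1|$, which is possible by \eqref{Vup}. Lemma \ref{iter} then applies around every point $(\bar x,\bar t)\in B_{R/2}\times[t_0-r^p,t_0]$.

We have $\lambda_j\le C2^{dmj}$ and $T_j\ge c2^{-(dm+1)j}$. By Lemma \ref{ball}, the cylinder $Q_j$ contains $B_{\varrho_j}\times[-\varrho_j,0]$, where $\varrho_j=c2^{-bj}$ and $b=\max\{dm/(\sigma p),dm+1\}$. Define $\alpha$ by $2^{-b\alpha}=1-\eta$. Then
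\[
\essosc_{B_\varrho(\bar x)\times[\bar t-\varrho,\bar t]}u\le C\varrho^\alpha\qquad\text{for }0<\varrho\le\varrho_1.
\]
Since $(\bar x,\bar t)$ is arbitrary and $|u|\le1$, this gives the stated estimate.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
Inequality \eqref{S} implies \eqref{Vlow}, which is all that Lemmas \ref{scales} and \ref{iter} require. Fix $(\bar x,\bar t)\in\Omega\times\operatorname{int}I$. We scale and truncate as above, and we choose $\lambda_0$ so large that Lemma \ref{iter} applies around $(\bar x,t)$ for all $t\in[\bar t,\bar t+T_0]$. Given $j$, we use it with $t=\bar t+T_j/2$. Gauges are continuous, so the resulting cylinder $Q_j$ is a neighbourhood of $(\bar x,\bar t)$, and the essential oscillation of $u$ on it is at most $\omega_j$. Thus the essential upper and lower limits of $u$ agree at every point, and their common value is a continuous representative.
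\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm4}}]
We may assume that $|u|\le1$ and $\epsilon\le p$. Then $\NN(\rho^r)^p\le Cr^{-\epsilon}$ for $r\ge1$, and \eqref{Vup} gives $V(\lambda)\le C\lambda^{-N/\epsilon}$ for $\lambda\le1$. We enlarge $d$ in \eqref{Vlow} so that $d>N/\epsilon$. Lemma \ref{scales} then provides regular scales $\lambda_j$ for all $j\in\mathbb Z$.

Fix $(\bar x,\bar t)$ and $J\ge1$. We apply Lemma \ref{iter} around this point with the scales $\lambda_{-J},\lambda_{-J+1},\dots$, taking $r$ so large that $\NN(\rho^r)^p\le\lambda_{-J}$. After $J$ steps we reach the scale $\lambda_0$. By Lemma \ref{ball} and continuity in $L^2$, the essential oscillation of $u(\cdot,\bar t)$ on $B_\varrho(\bar x)$ is at most $\omega_J$, where $\varrho>0$ does not depend on $J$. Letting $J\to\infty$, we see that $u(\cdot,\bar t)$ is locally constant, hence constant. The equation now gives $\partial_tu=0$.
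\end{proof}

\section{Necessity of the growth condition}\label{sec6}

In this last section we recover \eqref{H} by testing the H\"older estimate on regularized plane waves.

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
\textbf{Case (i).} Fix $\chi\in C_0^\infty(\R^N)$ with $0\le\chi\le1$ and $\chi=1$ on $B_r$. Let $|\xi|$ be large, and put $g(x)=\chi(x)\cos(\xi\cdot x)$ and $P=1+\Psi(\xi)$. Since $|D_hg|\le|D_h\chi|+\chi\,|e^{\mathrm i\xi\cdot h}-1|$, we have $\E(g)\le CP$.

For $\tau\in(0,1)$, the functional
\[
w\mapsto\frac1p\int|\nabla'w|^p\,dx+\frac1{2p}\iint|D_hw|^p\,\nu(dh)\,dx+\frac1{2\tau}\|w-g\|_2^2
\]
is strictly convex, coercive and lower semicontinuous on $L^2(\R^N)$. Its minimizer $w$ satisfies $|w|\le1$ by truncation, and $\|w-g\|_2^2\le C\tau P$ by comparison with $g$. It is a time independent solution of the model equation with right-hand side $(g-w)/\tau$. Applying (i) to $(\tau/2)^{1/(p-1)}w$, we get $[w]_{C^\alpha(B_r)}\le C\tau^{-1/(p-1)}$.

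Let $z=\pi\xi/|\xi|^2$. Then $D_zg=-2\cos(\xi\cdot x)$ on $B_{r/2}$, and hence
\[
c\le\|D_zg\|_{L^2(B_{r/2})}\le C(\tau P)^{1/2}+C\tau^{-1/(p-1)}|\xi|^{-\alpha}.
\]
We take $\tau=c'/P$ with $c'$ so small that the first term on the right is at most $c/2$. This gives $P\ge c|\xi|^{\alpha(p-1)}$ for large $|\xi|$. Thus \eqref{H} holds with $s=\alpha(p-1)/p$.

\textbf{Case (ii).} Suppose first that $\nu=0$. If $n<N$, every bounded function of $x_N$ is a solution, which contradicts (ii). So $n=N$, and \eqref{H} holds.

Now let $\nu\ne0$. We show that (ii) implies (i). Fix $h_0\ne0$ in the support of $\n$, and let $R=|h_0|/4$ and $B^\pm=B_{2R}(\pm h_0)$. For $x\in B_R$, the numbers $m_\pm(x)=\nu(B^\pm-x)$ satisfy
\[
0<\nu(B_R(h_0))\le m_\pm(x)\le\nu(\{|h|\ge R\})<\infty.
\]
Let $u$ be as in (i), and define $\tilde u=\pm2$ on $B^\pm$ and $\tilde u=u$ elsewhere. Then $\tilde u$ solves the model equation in $B_R$ with a right-hand side $\tilde f$ bounded by a constant $C(p,\nu)$. For $x\in B_R$ and $y\in B^\pm$ set
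\[
a(x,y)=a(y,x)=1+\frac{\max\{\pm\tilde f(x),0\}}{(2\mp u(x))^{p-1}\,m_\pm(x)},
\]
and set $a=1$ for all other pairs. Then $1\le a\le\Lambda$ with $\Lambda=\Lambda(p,\nu)$. Replacing the coefficient $1$ by $a$ adds $-\tilde f$ to $\mathcal L\tilde u$ in $B_R$. Hence $\tilde u/2$ solves an equation \eqref{eq} with $f=0$ in $B_R$. Statement (ii) now gives a uniform H\"older bound for $u$ on a ball around the origin, which is (i).
\end{proof}

\end{document}
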